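\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{pro}[theo]{Proposition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\DeclareMathOperator{\divop}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\BS}{\mathcal{B}}
\newcommand{\Cone}{\mathcal{C}}

\begin{document}

\title[Prandtl's lifting problem in the Euler equations]{Prandtl's lifting problem, generalized Beltrami wakes and induced drag in the Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the wing theory that Prandtl formulated in 1918, a wing is represented by a compactly supported field of bound vorticity in a uniform stream, and the vorticity that it sheds trails along the stream lines. The classical theory replaces these lines with straight ones. In the nonlinear problem the wake is carried by the velocity that it induces and deforms over an infinite length, and the existence of such a steady three-dimensional Euler flow has remained open.

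We prove that the nonlinear problem has a smooth solution on $\RR^3$ for every smooth load, with no symmetry assumption, as soon as the speed of the stream exceeds an explicit threshold. We show that these flows cannot produce lift without a strictly positive drag, and that they obey Prandtl's bound for the induced drag, with its sharp constant, up to a higher order error. We also justify the description of the roll-up of the wake by the time-dependent two-dimensional Euler equations.

The wake is a Beltrami field with nonconstant factor. We construct it by extending the Grad--Rubin scheme of Enciso, Poyato and Soler from stream tubes of finite length to tubes that reach infinity, where H\"older estimates have to be replaced by quantities that the transport conserves.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A bounded body in a smooth potential stream of an ideal fluid feels no force. Lanchester and Prandtl explained how a wing escapes this paradox: it leaves behind a wake of vorticity, whose impulse accounts for the lift and whose energy accounts for a drag that owes nothing to viscosity. In the general form of the theory \cite{Prandtl} (see also \cite[Chapter III]{KB}), the wing is replaced by a region of fluid on which a force acts at right angles to the velocity. This force is described by a field $b\in C_c^\infty(\RR^3,\RR^3)$, called the \emph{bound vorticity} or \emph{load}. With unit density, the equations are
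\begin{equation}\label{euler}
(u\cdot\nabla)u+\nabla p=b\times u,\qquad \divop u=0\qquad\text{in }\RR^3.
\end{equation}
The stream arrives undisturbed with speed $U>0$ in the direction $e=(1,0,0)$:
\begin{equation}\label{upstream}
(u,p)\to(Ue,0)\ \text{ uniformly as }x_1\to-\infty,\qquad \curl u=0\ \text{ for }x_1\ll0.
\end{equation}
The force on the wing is the Kutta--Joukowski force
\[
F:=\int_{\RR^3}u\times b\,dx .
\]
Its components $D:=F_1$ and $L:=F_3$ are the \emph{induced drag} and the \emph{lift}.

Since the force does no work, the Bernoulli function is constant on the stream lines that come from upstream, and \eqref{euler} becomes
\begin{equation}\label{beltrami}
\curl u=b+fu,\qquad u\cdot\nabla f=-\divop b,\qquad \divop u=0.
\end{equation}
Away from the wing, $u$ is thus a \emph{generalized Beltrami field}, and the wake is the support of its proportionality factor $f$.

The classical theory rests on the linearization of \eqref{beltrami}, in which the wake follows the straight lines of the undisturbed stream. This approximation cannot be uniform, however light the load, because the wake eventually drifts and rolls up under its own induced velocity. The nonlinear problem is routinely treated numerically, and the roll-up is modelled by regarding $x_1$ as the time of a planar flow \cite{Kroo,Saffman,Spalart}. We know of no proof that \eqref{euler}--\eqref{upstream} has a solution with nonzero lift.

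The rigorous theory of steady flows has dealt with other situations. Three-dimensional lifting flows have been analyzed with a wake of prescribed position \cite{BCLP}, and a free vortex line behind an airfoil has been constructed in two dimensions \cite{CXZ}. The rotational flows past an obstacle recently obtained in \cite{WWW} are axisymmetric, so they carry no lift. Without symmetry, there are rotational flows through channels of finite length \cite{Alber,BW} and flows confined to solid tori \cite{GLT,EPP}. The results closest to ours concern force-free fields and use the method of Grad and Rubin \cite{GR}, in bounded domains \cite{Bineau,BA} and in exterior ones \cite{KNW,EPS}. In the latter the variable part of the factor is supported in a bounded stream tube.

In this paper we solve the nonlinear problem. The size of a load is measured by a circulation and a vorticity,
\begin{align*}
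\Gamma(b)&:=\|\divop b\|_{L^1(\RR^3)}+\sup_{x_1}\|b(x_1,\cdot)\|_{L^1(\RR^2)},\\
\Lambda(b)&:=\int_\RR\|\divop b(x_1,\cdot)\|_{L^\infty(\RR^2)}\,dx_1+\|b\|_{L^\infty(\RR^3)}.
\end{align*}
Our main result (Theorem \ref{T.exist}) is that \eqref{euler}--\eqref{upstream} has a $C^\infty$ solution with $|u-Ue|\le\mu U/2$ whenever
\begin{equation}\label{mu}
\mu:=\frac{\sqrt{11\,\Gamma(b)\Lambda(b)}}{U}\le1 .
\end{equation}
This condition is scale invariant and does not involve higher derivatives of $b$. The load may also depend on the flow, as it does when the geometry of the wing is prescribed instead of its circulation.

We then establish the main predictions of wing theory for these flows. First, $D>0$ unless the whole force vanishes (Theorem \ref{T.drag}). This holds in the full range \eqref{mu}, although the classical exact formula for $D$ is the integral of an indefinite quadratic form. The argument also applies a priori to flows with vortex sheets past solid wings (Theorem \ref{T.solid}). Second, suppose that the wing lies in a ball of radius $\ell$ and that its front view lies in an ellipse with half span $a$ and half height $c$. Then (Theorem \ref{T.prandtl})
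\[
L^2\le2\pi a(a+c)\,U^2D+C\mu^{5/2}U^4\ell^4
\]
with an absolute constant $C$. The coefficient $2\pi a(a+c)$ is optimal, and as $c\to0$ it becomes that of Prandtl's elliptic wing. Third, for a load $\varepsilon b_0$ the forces are given to leading order by the linear theory (Theorem \ref{T.linear}). At distances of order $1/\varepsilon$ the wake converges to a solution of the two-dimensional Euler equations (Theorem \ref{T.rollup}).

We take from Enciso, Poyato and Soler \cite{EPS} the idea on which the construction is based. A Beltrami factor can be prescribed freely at the entrance of a stream tube that does not recur. One can then alternate between dragging it along the current velocity field and recovering a new field from a linear elliptic problem in the unbounded domain. For \eqref{beltrami}, one step $u\mapsto\widehat u$ of this scheme reads
\begin{equation}\label{scheme}
\left\{\begin{array}{l}
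u\cdot\nabla f=-\divop b,\\
f=0\ \text{ for }x_1\ll0,
\end{array}\right.
\qquad
\left\{\begin{array}{l}
\curl\widehat u=b+fu,\quad\divop\widehat u=0,\\
\widehat u\to Ue\ \text{ as }x_1\to-\infty.
\end{array}\right.
\end{equation}
In \cite{EPS} the tube returns to the boundary in a bounded time, which makes the scheme a contraction in H\"older norms. A wake never returns, and uniform H\"older bounds are not to be expected. By Theorem \ref{T.rollup}, such bounds for $f/\varepsilon$, uniform in $\varepsilon$, would prevent the corresponding planar Euler flow from creating small scales.

We use instead two quantities that the transport preserves behind the wing: the supremum of $|f|$ and the flux of $|f|u$ through a cross section. They bound the three-dimensional vorticity in $L^1\cap L^\infty$ on every plane $x_1=\text{const}$, which is enough to control the velocity. Compactness yields a fixed point, and smoothness is recovered afterwards, one bounded set at a time. The use of $L^1\cap L^\infty$ bounds and log-Lipschitz flows comes from Yudovich's planar theory \cite{Yudovich}. A compactness argument for merely bounded factors was used in bounded domains by Boulmezaoud and Amari \cite{BA}. Our results on the forces rest on a different observation: by Bernoulli's law, the axial velocity perturbation is a singular integral of a quadratic expression, up to a term that decays away from the wing.

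We do not prove that the solution is unique, so the results on the forces and on the wake are proved for every solution with $|u-Ue|\le U/2$. Nor do we prove existence for an impermeable wing, whose wake would be a vortex sheet.

The elliptic half of \eqref{scheme} is studied in Section \ref{S.divcurl}. Section \ref{S.scheme} treats the transport half and contains the existence theorem. Lift and drag are discussed in Section \ref{S.forces}, and the limit of light loads in Section \ref{S.limit}. An estimate for singular integrals is postponed to Section \ref{S.singular}. Appendix \ref{App} states the classical results that we use.

\subsubsection*{Notation}
We write $x=(t,y)$, with $t=x_1$ and $y=(x_2,x_3)$, and $v=(v_1,v')$ for vectors. The ball of radius $R$ centered at the origin is $B_R$. Loads are supported in $B_\ell$, and $\Cone_\ell:=\{|y|\le t+2\ell\}$. For the slabs $S_n:=[n,n+1]\times\RR^2$, $n\in\mathbb Z$, we set
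\[
\|h\|_{(r)}:=\sup_n\|h\|_{L^r(S_n)},
\]
and $\|\omega\|_{(1)}:=\sup_n|\omega|(S_n)$ if $\omega$ is a measure. Matrices carry the Frobenius norm. A field is \emph{log-Lipschitz with constant $A$} if
\[
|v(x)-v(z)|\le A|x-z|\log\frac2{|x-z|}\qquad\text{for }0<|x-z|\le1 .
\]
The scaling $u\mapsto u(\lambda\,\cdot)/U$, $p\mapsto p(\lambda\,\cdot)/U^2$, $b\mapsto\lambda b(\lambda\,\cdot)/U$ preserves \eqref{euler} and $\mu$, and divides $F$ by $U^2\lambda^2$. Hence we take $U=1$ except in the statements where $U$ is displayed.

\section{The div-curl problem for vorticities that do not decay}\label{S.divcurl}

The vorticity of a wake does not decay downstream, but its mass per unit length is bounded. We show here that this suffices to work with the Biot--Savart integral
\[
\BS\omega(x):=\frac1{4\pi}\int_{\RR^3}\frac{d\omega(z)\times(x-z)}{|x-z|^3}.
\]
We allow $\omega$ to be a measure in order to include vortex sheets in Section \ref{S.forces}.

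\begin{lem}\label{L.BS}
Let $\omega$ be a vector-valued measure with $G:=\|\omega\|_{(1)}<\infty$.
\begin{enumerate}
\item For $R\ge1$, the region $|x-z|\ge R$ contributes at most $CG/R$ to $\BS\omega(x)$. The $L^1$ norm of $\BS\omega$ on any unit ball is at most $CG$.
\item $\divop\BS\omega=0$. If $\divop\omega=0$, then $\curl\BS\omega=\omega$.
\item $\|\BS\omega\|_{(r)}\le C_r(G+\|\BS\omega\|_{L^\infty})$ for $2<r<\infty$.
\item Let $v$ be bounded and divergence-free, with $v\to0$ uniformly as $t\to-\infty$. If $\curl v=\omega$ is supported in $\Cone_\ell$, then $v=\BS\omega$.
\end{enumerate}
\end{lem}

\begin{proof}
If $x\in S_n$, $z\in S_m$ and $|x-z|\ge R$, then $|x-z|\ge(R+|m-n|)/3$. The first claim follows by summing $G(R+|m-n|)^{-2}$ over $m$. Write $\BS\omega=v^{\rm near}+v^{\rm far}$, where $v^{\rm far}$ is the contribution of $|x-z|\ge1$. Then $|v^{\rm far}|\le CG$, and $\|v^{\rm near}\|_{(1)}\le CG$ by Fubini's theorem. This proves (1).

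Let $\chi_R=\chi(\cdot/R)$, where $\chi\in C_c^\infty(B_2)$ equals $1$ on $B_1$. The fields $\BS(\chi_R\omega)$ are divergence-free, and they converge to $\BS\omega$ in $L^1_{\rm loc}$ by (1). If $\divop\omega=0$, then
\[
\curl\BS(\chi_R\omega)=\chi_R\omega+\nabla(-\Delta)^{-1}(\nabla\chi_R\cdot\omega).
\]
The measure $\nabla\chi_R\cdot\omega$ has mass at most $CG$ and vanishes on $B_R$. So the last term is $O(R^{-2})$ on bounded sets, and (2) follows.

For $z\in S_m$, the function $(1+|\cdot-z|^2)^{-1}$ has norm at most $C(1+|m-n|)^{2/r-2}$ in $L^r(S_n)$. This is summable in $m$ when $r>2$, so Minkowski's inequality gives $\|v^{\rm far}\|_{(r)}\le C_rG$. For $v^{\rm near}$ we interpolate between its $L^1$ bound and $|v^{\rm near}|\le\|\BS\omega\|_{L^\infty}+CG$. This yields (3).

In (4), the field $v-\BS\omega$ is harmonic by (2). It is bounded by (1) and the mean value property, so it is constant. Since $\supp\omega\subset\Cone_\ell$, part (1) shows that $\BS\omega\to0$ uniformly as $t\to-\infty$. Hence the constant is zero.
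\end{proof}

The next estimate is the source of the explicit threshold \eqref{mu}.

\begin{pro}\label{P.BS}
Suppose that $|\omega|\le W$ and that $\|\omega(t,\cdot)\|_{L^1(\RR^2)}\le G$ for all $t$. Then
\[
|\BS\omega|\le\tfrac12\sqrt{\pi GW},
\]
and $\BS\omega$ is log-Lipschitz with constant $C_0(G+W)$, where $C_0$ is absolute. If the fields $\omega_k$ obey the same bounds and converge locally uniformly to $\omega$, then $\BS\omega_k\to\BS\omega$ locally uniformly.
\end{pro}

\begin{proof}
Define $\rho$ by $\pi\rho^2W=G$. Among densities on $\RR^2$ bounded by $W$ and of mass at most $G$, the integral against a positive, radially decreasing kernel is largest for $W$ times the indicator of the centered disk of radius $\rho$. Applying this on each plane,
\[
|\BS\omega(x)|\le\frac W{4\pi}\int_{|\eta|<\rho}\int_\RR\frac{ds\,d\eta}{s^2+|\eta|^2}=\frac{\pi\rho W}2=\frac12\sqrt{\pi GW}.
\]
Now fix $x$ and split $\omega$ into its restriction to $x+B_3$ and a remainder. The first part gives a log-Lipschitz field with constant $CW$, by the classical estimate for the gradient of the Newtonian potential of a bounded density. The field of the remainder has gradient at most $CG$ on $x+B_1$, by summation over slabs. The last assertion follows from Lemma \ref{L.BS}(1) and the local integrability of the kernel.
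\end{proof}

\section{A Grad--Rubin scheme for wakes of infinite length}\label{S.scheme}

We now turn to the existence theorem. We first solve the transport problem in \eqref{scheme}, then identify the fixed points of the scheme with the flows that we are looking for, and finally find a fixed point.

\subsection{Transport of the factor}

Let $v$ be a divergence-free field, either smooth or log-Lipschitz, with $\delta:=\|v\|_{L^\infty}\le1/2$. The field $u=e+v$ has a global flow $\Phi_s$ (Theorem \ref{A.flow}). Given a load $b$, we define
\begin{equation}\label{defomega}
f(x):=-\int_{-\infty}^0(\divop b)(\Phi_s(x))\,ds,\qquad \omega[v,b]:=b+fu .
\end{equation}

\begin{lem}\label{L.transport}
The field $\omega=\omega[v,b]$ has the following properties.
\begin{enumerate}
\item It is continuous and divergence-free.
\item $|\omega|\le3\Lambda(b)$, and $\|\omega(t,\cdot)\|_{L^1(\RR^2)}\le\frac2{\sqrt3}\Gamma(b)$ for all $t$.
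\item For each $(t,y)\in\supp\omega$ there is $(t_0,y_0)\in\supp b$ with $t_0\le t$ and $|y-y_0|\le2\delta(t-t_0)$. In particular, $\supp\omega\subset\Cone_\ell$.
\item Let $v_k$ be fields as above, with a common log-Lipschitz constant, that converge to $v$ locally uniformly. Let $b_k\to b$ in $C^1$, with supports in $B_\ell$. Then $f_k\to f$ and $\omega[v_k,b_k]\to\omega$ locally uniformly.
\end{enumerate}
\end{lem}

\begin{proof}
The angle between $u$ and $e$ is at most $\pi/6$, and
\begin{equation}\label{cone}
u_1\ge\tfrac12,\qquad |u|\le\tfrac32,\qquad |u|\le\tfrac2{\sqrt3}u_1,\qquad |u'|\le2\delta u_1 .
\end{equation}
Thus $t$ increases at a rate of at least $1/2$ along stream lines. For $x$ in a bounded set, the integral in \eqref{defomega} therefore extends over a bounded range of $s$. The continuity of $f$ and part (4) follow from Theorem \ref{A.flow}. The last inequality in \eqref{cone} gives (3), for $f$ as well as for $\omega$. Using $t$ as the parameter of the stream line, we also get
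\[
|f|\le2\int_\RR\|\divop b(t,\cdot)\|_{L^\infty}\,dt,
\]
so $|\omega|\le3\Lambda(b)$.

For the remaining claims we may assume that $v$ is smooth, by mollifying it and using (3) and (4). Then $f$ is smooth and $\divop(fu)=u\cdot\nabla f=-\divop b$, which proves (1). The function $|f|$ is locally Lipschitz, and $\divop(|f|u)\le|\divop b|$ almost everywhere. Its support meets each half-space $\{x_1\le t\}$ in a compact set. Integrating over this half-space,
\[
\int_{\RR^2}|f|u_1(t,y)\,dy\le\|\divop b\|_{L^1(\RR^3)} .
\]
The third inequality in \eqref{cone} now completes the proof of (2).
\end{proof}

Since $2\sqrt3\,\pi<11$, Lemma \ref{L.transport} and Proposition \ref{P.BS} give the basic estimate
\begin{equation}\label{basic}
|\BS\omega[v,b]|\le\tfrac12\sqrt{2\sqrt3\,\pi\,\Gamma(b)\Lambda(b)}\le\tfrac12\sqrt{11\,\Gamma(b)\Lambda(b)} .
\end{equation}
It does not depend on the modulus of continuity of $v$, and hence on how finely the wake has been folded.

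\subsection{Fixed points and their regularity}

\begin{defi}
An \emph{admissible flow} with load $b$ is a $C^\infty$ solution $(u,p)$ of \eqref{euler}--\eqref{upstream} such that $|u-Ue|\le U/2$.
\end{defi}

\begin{pro}\label{P.fixed}
A field $u=e+v$ is the velocity of an admissible flow if and only if $v$ is log-Lipschitz and divergence-free, $|v|\le1/2$, and $v=\BS\omega[v,b]$. In this case
\[
\curl v=\omega[v,b],\qquad p=\tfrac12(1-|u|^2),\qquad |v|\le\mu/2 .
\]
\end{pro}

\begin{proof}
With $H:=p+|u|^2/2$, the momentum equation reads
\begin{equation}\label{lamb}
(\curl u-b)\times u+\nabla H=0 .
\end{equation}
Suppose that the flow is admissible. Then $u\cdot\nabla H=0$, and every stream line comes from $t=-\infty$, so $H=1/2$. As $u$ does not vanish, $\curl u=b+fu$ for a smooth function $f$. This function is zero for $t\ll0$ and satisfies $u\cdot\nabla f=-\divop b$, so it is given by \eqref{defomega}. Lemmas \ref{L.transport} and \ref{L.BS}(4) show that $v=\BS\omega[v,b]$. This field is log-Lipschitz by Proposition \ref{P.BS}, and it is bounded by $\mu/2$ by \eqref{basic}.

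Conversely, let $v=\BS\omega$ with $\omega=\omega[v,b]$. By Lemmas \ref{L.BS} and \ref{L.transport}, $\curl v=\omega$ is supported in $\Cone_\ell$, and $v\to0$ uniformly as $t\to-\infty$. With $p:=(1-|u|^2)/2$ we obtain \eqref{upstream} and \eqref{lamb}. It only remains to prove that $v$ is smooth.

We say that a map is of class $C^{k,+}$ if on each bounded set it is $C^{k,\gamma}$ for some $\gamma>0$, which may depend on the set. The field $v$ and, by Theorem \ref{A.flow}, the flow $(s,x)\mapsto\Phi_s(x)$ are of class $C^{0,+}$. Assume that both are of class $C^{k,+}$. Then so are $f$ and $\omega$, because the range of integration in \eqref{defomega} is locally bounded. Interior Schauder estimates for $-\Delta v=\curl\omega$ give $v\in C^{k+1,+}$. Since $u$ is bounded, its flow is then of class $C^{k+1,+}$ too. By induction, $v\in C^\infty$.
\end{proof}

\subsection{Existence of a lifting flow}

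We state the theorem for loads that may respond to the flow. A \emph{load law} is a map $u\mapsto b[u]\in C_c^\infty(B_\ell,\RR^3)$, defined on the continuous fields with $|u-Ue|\le U/2$, that is continuous from the topology of locally uniform convergence to that of $C^1$.

\begin{theo}\label{T.exist}
For every $b\in C_c^\infty(\RR^3,\RR^3)$ and every $U>0$ with
\[
U^2\ge11\,\Gamma(b)\Lambda(b)
\]
there is a $C^\infty$ solution of \eqref{euler}--\eqref{upstream} on $\RR^3$ such that
\[
|u-Ue|\le\mu U/2,\qquad|\curl u|\le3\Lambda(b).
\]
More generally, let a load law satisfy $\Gamma(b[u])\le\Gamma$ and $\Lambda(b[u])\le\Lambda$ for all $u$, with $U^2\ge11\,\Gamma\Lambda$. Then there is an admissible flow $u$ with load $b[u]$.
\end{theo}

\begin{proof}
By Proposition \ref{P.fixed} and Lemma \ref{L.transport}, it suffices to prove the second statement. Set $A:=C_0(2\Gamma/\sqrt3+3\Lambda)$. Let $X$ be the set of divergence-free fields $v$ with $|v|\le1/2$ that are log-Lipschitz with constant $A$. This is a nonempty convex subset of $C(\RR^3,\RR^3)$. By the Arzel\`a--Ascoli theorem, it is compact for locally uniform convergence.

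The scheme \eqref{scheme} is the map
\[
\mathcal G(v):=\BS\,\omega\bigl[v,b[e+v]\bigr].
\]
The field $\mathcal G(v)$ is divergence-free by Lemma \ref{L.BS} and bounded by $1/2$ by \eqref{basic}. It is log-Lipschitz with constant $A$ by Proposition \ref{P.BS} and Lemma \ref{L.transport}(2). Hence $\mathcal G(X)\subset X$. Lemma \ref{L.transport}(4) and the last part of Proposition \ref{P.BS} show that $\mathcal G$ is continuous. It therefore has a fixed point by Theorem \ref{A.ST}, and Proposition \ref{P.fixed} applies.
\end{proof}

\begin{rem}
In lifting-line theory the circulation of a wing section is proportional to the component of the local velocity along the normal $n$ to the section. A regularized form of this law is $b[u]=\kappa\,\bigl(n\cdot(\varrho*u)\bigr)e_2$. Here $n$ is smooth, $\kappa\in C_c^\infty(B_\ell)$ describes the chord, $\varrho$ is a compactly supported mollifier and $e_2=(0,1,0)$. Theorem \ref{T.exist} applies to this law when $\kappa$ is small in $C^1$.
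\end{rem}

\section{Lift and induced drag}\label{S.forces}

This section is concerned with the forces. For $u=e+v$ we introduce
\[
T:=v\otimes v-\tfrac12|v|^2I,\qquad\text{so that}\qquad|T|=\tfrac{\sqrt3}2|v|^2 .
\]
If $\divop v=0$ and $p=(1-|u|^2)/2$, then $g:=\divop(u\otimes u+pI)$ can be written as
\begin{equation}\label{g}
g=\partial_tv-\nabla v_1+\divop T=(\curl v)\times e+\divop T .
\end{equation}
For an admissible flow, $g=b\times u$ and $F=-\int g$.

\subsection{The sign of the drag}

The following result uses no smoothness. The identity in its second part is classical (see \cite{Saffman,Spalart}). What has to be proved is that it is meaningful for a wake that may spread indefinitely, and that the integral has a sign.

\begin{pro}\label{P.drag}
Let $v\in L^\infty(\RR^3,\RR^3)$ be divergence-free, with $|v|\le1/2$ outside some ball and $v\to0$ uniformly as $t\to-\infty$. Suppose that $\curl v$ is a measure supported in $\Cone_\ell$ with $\|\curl v\|_{(1)}<\infty$, and that the distribution \eqref{g} is supported in $B_\ell$. Set $F:=-\langle g,1\rangle$.
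\begin{enumerate}
\item In each half-space $\{t\le t_*\}$ one has $v(x)=O(|x|^{-3/2})$ as $|x|\to\infty$.
\item The integral $\frac12\int_{\RR^2}(|v'|^2-v_1^2)(t,y)\,dy$ equals $F_1$ for almost every $t>\ell$ and vanishes for almost every $t<-\ell$.
\item Either $F_1>0$ or $F=0$.
\end{enumerate}
\end{pro}

\begin{proof}
In this proof the constants may depend on $v$. We start with a formula for $v_1$. By Lemma \ref{L.BS}, $\|v\|_{(r)}<\infty$ for $2<r<\infty$, so $\|T\|_{(4/3)}$ and $\|T\|_{(2)}$ are finite. Let $Q$ be the solution of $\Delta Q=\divop\divop T$ given by Lemma \ref{L.singular}. Let $q$ be the convolution of $\divop g$ with $(4\pi|x|)^{-1}$, which is $O(|x|^{-2})$ at infinity.

Taking the divergence of \eqref{g}, we see that $v_1-Q-q$ is harmonic. The averages of $|v_1|$, $|Q|$ and $|q|$ over $B_{2R}\setminus B_R$ tend to zero. For $v_1$ this follows from $\|v\|_{(4)}<\infty$, and for $Q$ from \eqref{Qmean}. Therefore
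\begin{equation}\label{v1}
v_1=Q+q .
\end{equation}
In particular $q$ is locally square integrable, so $q\in L^2(\RR^3)$.

By \eqref{v1} and \eqref{Qmean}, the average of $|v_1|$ over $B_R$ is $O(R^{-3/2})$. If $t\le t_*$ and $|x|$ is large, the ball with center $x$ and radius $|x|/2$ does not meet $\Cone_\ell$. The field $v$ is harmonic in this ball, so $|\nabla v_1(x)|\le C|x|^{-5/2}$. The same estimate and the identity $\partial_tv=\nabla v_1$ hold on the whole ray $\{x-se:s\ge0\}$, where $|x-se|\ge(|x|+s)/2$. Integrating along the ray gives (1).

Hence $T=O(|x|^{-3})$ in each half-space $\{t\le t_*\}$. The first component of \eqref{g} is $\divop(Te)=g_1$. We test it with $\varphi(t)\chi(x/R)$, where $\chi$ is the cutoff used in Lemma \ref{L.BS}, $\varphi$ vanishes for large $t$, and $\varphi'\in C_c^\infty(\RR\setminus[-\ell,\ell])$. The term containing $\nabla\chi$ is $O(1/R)$. Letting $R\to\infty$,
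\[
\int_\RR\varphi'(t)\int_{\RR^2}T_{11}(t,y)\,dy\,dt=\varphi(0)F_1=-F_1\int_\ell^\infty\varphi'(t)\,dt .
\]
Since $T_{11}=(v_1^2-|v'|^2)/2$, this is (2).

To prove (3), assume that $F_1\le0$. By (2), $\int|v|^2dy\le2\int v_1^2\,dy$ for almost every $|t|>\ell$. Set $E(R):=\|v\|_{L^2(\{|t|<R\})}$, which is finite by (1). For large $R$, \eqref{v1} and \eqref{QL2} give
\[
E(R)\le E(\ell)+\sqrt2\,\|v_1\|_{L^2(\{|t|<R\})}\le C+\sqrt2\,\|T\|_{L^2(\{|t|<2R\})} .
\]
We use this inequality twice. As $\|T\|_{(2)}<\infty$, it shows that $E(R)\le CR^{1/2}$. As $|T|\le\frac{\sqrt3}4|v|$ outside a ball, it also shows that
\[
E(R)\le C+\frac{\sqrt6}4E(2R).
\]
After $k$ iterations we get $E(R)\le C+C(\sqrt3/2)^kR^{1/2}$, with $C$ independent of $k$ and $R$. Letting $k\to\infty$, we conclude that $v\in L^2(\RR^3)$.

Then $T\in L^1(\RR^3)$, and the Fourier transforms $\widehat T$ and $\widehat g$ are continuous. From \eqref{g},
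\[
i\xi_1\,\xi\times\widehat v(\xi)=\xi\times\bigl(\widehat g(\xi)-i\widehat T(\xi)\xi\bigr)\qquad\text{for almost every }\xi .
\]
The right-hand side is continuous, and its quotient by $\xi_1$ is locally square integrable. It must therefore vanish on the plane $\xi_1=0$. Take $\xi=s\theta$ with $\theta\perp e$, divide by $s$ and let $s\to0$. We find that $\theta\times\widehat g(0)=0$ for all $\theta\perp e$, so $F=-\widehat g(0)=0$.
\end{proof}

\begin{theo}\label{T.drag}
Let $u=Ue+v$ be an admissible flow with vorticity $\omega$. Then $v(t,\cdot)\in L^2(\RR^2)$ for all $t$. On every plane $t=\text{const}>\ell$,
\begin{equation}\label{trefftz}
D=\frac12\int_{\RR^2}\bigl(|v'|^2-v_1^2\bigr)\,dy,\qquad L=U\int_{\RR^2}x_2\,\omega_1\,dy-\int_{\RR^2}v_1v_3\,dy .
\end{equation}
Moreover, $D>0$ unless $F=0$.
\end{theo}

\begin{proof}
Proposition \ref{P.drag} applies, by Proposition \ref{P.fixed} and Lemma \ref{L.transport}. Its part (1) shows that the first integral is continuous in $t$. So only the formula for $L$ remains to be proved. The third component of \eqref{g} is $g_3=-\omega_2+(\divop T)_3$, and $\omega_2=\divop(x_2\omega)$. It suffices to integrate over the half-space $\{x_1<t\}$, in which $\omega$ has bounded support and $T=O(|x|^{-3})$.
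\end{proof}

Proposition \ref{P.drag} does not depend on how the force is produced. It therefore applies to a solid wing that sheds a vortex sheet, whenever such a flow exists and satisfies the following hypotheses away from the wing.

\begin{theo}\label{T.solid}
Let $(u,p)$ be a weak solution of the unforced steady Euler equations outside $\overline{B_\rho}$, with zero net mass flux out of the ball. Suppose that
\[
p=\tfrac12(U^2-|u|^2),\qquad |u-Ue|\le U/2,
\]
and that $u\to Ue$ uniformly as $t\to-\infty$. Suppose also that $\curl u$ is a measure supported in some cone $\Cone_\ell$, with $\|\curl u\|_{(1)}<\infty$. Define the force on the contents of the ball by
\[
F:=\int(u\otimes u+pI)\nabla\chi\,dx,
\]
where $\chi\in C_c^\infty(\RR^3)$ equals $1$ near $\overline{B_\rho}$. Then $F_1>0$ unless $F=0$.
\end{theo}

\begin{proof}
The force does not depend on $\chi$, by the momentum equation. Let $v=u-e$, and let $\zeta$ be a smooth function that vanishes on $B_{2\rho}$ and equals $1$ outside $B_{3\rho}$. The function $v\cdot\nabla\zeta$ is bounded and, as there is no net flux, has integral zero. By Theorem \ref{A.Bog}, it is the divergence of a field $z\in W_0^{1,4}(B_{4\rho})$, which is bounded by the Sobolev embedding. After enlarging $\ell$, the field $\zeta v-z$ satisfies the hypotheses of Proposition \ref{P.drag}. Taking $\chi=1$ on $B_{5\rho}$ shows that the two definitions of $F$ agree.
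\end{proof}

\subsection{A nonlinear form of Prandtl's bound}

We next estimate how much drag is needed to produce a given lift. The test function in the proof is that of the linear minimization problem of Prandtl and Munk \cite{Prandtl,Munk}.

\begin{theo}\label{T.prandtl}
Let $0<a,c\le\ell$, and let $b$ be supported in
\[
B_\ell\cap\{x_2^2/a^2+x_3^2/c^2\le1\}.
\]
If $\mu\le1$, every admissible flow with load $b$ satisfies
\[
L^2\le2\pi a(a+c)\,U^2D+C\mu^{5/2}U^4\ell^4,
\]
where $C$ is an absolute constant.
\end{theo}

\begin{proof}
We scale so that $U=\ell=1$, and assume that $\mu>0$. The cross sections of $B_1$ have area at most $\pi$, so $\Gamma(b)\le\pi\Lambda(b)$ and hence $\Gamma(b)\le\mu$. Recall that $|v|\le\mu/2$ and that $D=\int(v\times b)_1$. Using Lemmas \ref{L.transport} and \ref{L.BS}(3), we obtain
\[
\|g\|_{L^1}\le C\mu,\qquad |D|+\|T\|_{(2)}+\|T\|_{(4/3)}\le C\mu^2 .
\]

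We look for a plane that is far enough from the wing for $v_1$ to be small, but close enough for the wake to have hardly spread. Let $R:=2\mu^{-1/4}$. For $t\ge2$ we have $|q(x)|\le C\mu|x|^{-2}$, so $\|q(t,\cdot)\|_{L^2}\le C\mu/t$. By \eqref{QL2} with $2R$ in place of $R$, there is $t\in(R,2R)$ for which $\|Q(t,\cdot)\|_{L^2}\le C\mu^2$. On this plane, \eqref{v1} and \eqref{trefftz} give
\begin{equation}\label{plane}
\|v_1\|_{L^2}\le C\mu^{5/4},\qquad\|v'\|_{L^2}^2\le2D+C\mu^{5/2}\le C\mu^2 .
\end{equation}

By Lemma \ref{L.transport}(3), $\omega(t,\cdot)$ is supported within distance $d:=5\mu^{3/4}$ of the ellipse. Let $h(\theta)=(a^2\cos^2\theta+c^2\sin^2\theta)^{1/2}$ be the support function of the ellipse, so that $h+d$ is that of its neighborhood. With $\sigma:=\mu^{1/2}$,
\[
(h+d)^2\le(1+\sigma)h^2+(1+\sigma^{-1})d^2=\tilde a^2\cos^2\theta+\tilde c^2\sin^2\theta ,
\]
where $\tilde a\le a+C\mu^{1/2}$ and $\tilde c\le c+C\mu^{1/2}$. Thus $\omega(t,\cdot)$ is supported in the ellipse $\widetilde{\mathcal E}$ with semiaxes $\tilde a$ and $\tilde c$.

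The exterior of $\widetilde{\mathcal E}$ is the conformal image of $\{|\zeta|>1\}$ under
\[
x_2+ix_3=\tfrac12(\tilde a+\tilde c)\zeta+\tfrac12(\tilde a-\tilde c)\zeta^{-1}.
\]
Define $\psi:=x_2$ in $\widetilde{\mathcal E}$ and $\psi:=\tilde a\operatorname{Re}\zeta^{-1}$ outside. This function is Lipschitz and $O(|y|^{-1})$ at infinity. By conformal invariance of the Dirichlet integral, $\|\nabla\psi\|_{L^2}^2=\pi\tilde a\tilde c+\pi\tilde a^2$. Integrating by parts,
\[
\Bigl|\int x_2\omega_1\,dy\Bigr|=\Bigl|\int\psi\,(\partial_2v_3-\partial_3v_2)\,dy\Bigr|\le\sqrt{\pi\tilde a(\tilde a+\tilde c)}\,\|v'\|_{L^2}.
\]
By \eqref{plane}, this is $O(\mu)$, while $|\int v_1v_3\,dy|\le C\mu^{9/4}$. Hence \eqref{trefftz} gives
\[
L^2\le\bigl(\pi a(a+c)+C\mu^{1/2}\bigr)\bigl(2D+C\mu^{5/2}\bigr)+C\mu^{13/4}.
\]
The theorem follows because $|D|\le C\mu^2$.
\end{proof}

\section{The linear theory and the roll-up of the wake}\label{S.limit}

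We finish the analysis by recovering the two classical approximations. Throughout this section $U=1$, $b_0$ is a fixed load, and $u^\varepsilon=e+v^\varepsilon$ is any admissible flow with load $\varepsilon b_0$. Such flows exist for small $\varepsilon>0$ by Theorem \ref{T.exist}. We denote their factor, vorticity, lift and drag by $f^\varepsilon$, $\omega^\varepsilon$, $L^\varepsilon$ and $D^\varepsilon$.

By Lemma \ref{L.transport}, the fields $\omega^\varepsilon/\varepsilon=\omega[v^\varepsilon,b_0]$ satisfy the hypotheses of Proposition \ref{P.BS} uniformly in $\varepsilon$. So the fields $v^\varepsilon/\varepsilon$ are uniformly bounded and uniformly log-Lipschitz. We write
\[
w_0(y):=-\int_\RR\divop b_0(t,y)\,dt,\qquad K(y):=\frac{(-x_3,x_2)}{2\pi|y|^2}.
\]
The function $w_0$ is smooth and compactly supported, and its integral is zero. Integration in $t$ shows that $\BS(we)=(0,K*w)$ for any $w=w(y)$ in $L^1\cap L^\infty(\RR^2)$.

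\subsection{The forces for light loads}

\begin{theo}\label{T.linear}
As $\varepsilon\to0$,
\[
L^\varepsilon=\varepsilon\int_{\RR^2}x_2w_0\,dy+O(\varepsilon^2),\qquad
D^\varepsilon=\frac{\varepsilon^2}2\int_{\RR^2}|K*w_0|^2\,dy+o(\varepsilon^2).
\]
\end{theo}

\begin{proof}
The first formula follows from the definition of $F$, since
\[
\int(e\times b_0)_3\,dx=\int(b_0)_2\,dx=-\int x_2\divop b_0\,dx .
\]
For the second, let $\omega^0:=\omega[0,b_0]$ and $v^0:=\BS\omega^0$, which are smooth. By Lemma \ref{L.transport}(4) and Proposition \ref{P.BS}, $v^\varepsilon/\varepsilon\to v^0$ locally uniformly. Since $\omega^0-b_0$ is parallel to $e$,
\[
\frac{D^\varepsilon}{\varepsilon^2}\to\int(v^0\times b_0)_1\,dx,\qquad (v^0\times b_0)_1=(v^0\times\omega^0)_1=-\divop(T^0e),
\]
where $T^0$ is the tensor $T$ formed with $v^0$.

The field $\omega^0-\mathbf 1_{\{t>0\}}w_0e$ is bounded and compactly supported, so it contributes $O(|x|^{-2})$ to $v^0$. As $\int w_0=0$, the contribution of $\mathbf 1_{\{t>0\}}w_0e$ is at most
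\[
C\int_0^\infty\bigl((t-s)^2+|y|^2\bigr)^{-3/2}\,ds
\]
at distance greater than $2\ell$ from the positive $t$-axis. Hence $v^0=O(|x|^{-2})$ in each half-space $\{t\le t_*\}$, and $|v^0|\le C(1+|y|)^{-2}$ everywhere. By the divergence theorem, for $t>\ell$,
\[
\int(v^0\times b_0)_1\,dx=\frac12\int_{\RR^2}\bigl(|(v^0)'|^2-(v_1^0)^2\bigr)(t,y)\,dy .
\]
Proposition \ref{P.BS}, applied to translates of $\omega^0$, shows that $v^0(t,\cdot)\to(0,K*w_0)$ pointwise as $t\to\infty$. We conclude by dominated convergence.
\end{proof}

\begin{rem}
In particular, there are admissible flows with nonzero lift. Moreover, the coefficient in Theorem \ref{T.prandtl} is optimal. Indeed, let $\mathcal E$ be the ellipse with semiaxes $a,c<\ell$. Take $b_0=\eta(t)k(y)e_2$, where $\eta$ is supported near $0$, $\int\eta=1$, and $k\in C_c^\infty(\mathcal E)$ tends to $\mathbf 1_{\mathcal E}$ in $L^2$. Then $w_0=-\partial_2k$ and $\int x_2w_0\to\pi ac$. The function $\psi$ associated with $\mathcal E$ satisfies $\Delta\psi=\frac{a+c}c\,\partial_2\mathbf 1_{\mathcal E}$, as one sees from the jump of its normal derivative. Since $k\mapsto K*\partial_2k$ is bounded on $L^2$, we get $\|K*w_0\|_{L^2}^2\to\pi ac^2/(a+c)$. Thus $\lim_{\varepsilon\to0}(L^\varepsilon)^2/D^\varepsilon$ can be made arbitrarily close to $2\pi a(a+c)$.
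\end{rem}

\subsection{The wake at large distances}

\begin{theo}\label{T.rollup}
Let $w(\tau,y)$ be the solution of the planar Euler equations
\begin{equation}\label{euler2}
\partial_\tau w+\divop_y\bigl(w\,K*w\bigr)=0,\qquad w(0,\cdot)=w_0 .
\end{equation}
Then, locally uniformly in $(\tau,y)\in(0,\infty)\times\RR^2$ as $\varepsilon\to0$,
\[
\varepsilon^{-1}f^\varepsilon(\tau/\varepsilon,y)\to w(\tau,y),\qquad
\varepsilon^{-1}v^\varepsilon(\tau/\varepsilon,y)\to\bigl(0,(K*w)(\tau,y)\bigr).
\]
\end{theo}

\begin{proof}
It is equivalent to prove the convergence of
\[
w^\varepsilon(\tau,y):=\varepsilon^{-1}f^\varepsilon(\ell+\tau/\varepsilon,y),\qquad V^\varepsilon(\tau,y):=\varepsilon^{-1}v^\varepsilon(\ell+\tau/\varepsilon,y).
\]
For $\tau\ge0$, the function $w^\varepsilon$ is transported by the planar field $(V^\varepsilon)'/(1+\varepsilon V_1^\varepsilon)$. This field is bounded and log-Lipschitz in $y$, uniformly in $\tau$ and $\varepsilon$. Lemma \ref{L.transport} shows that $w^\varepsilon(\tau,\cdot)$ is supported in $\{|y|\le C(1+\tau)\}$ and that $w^\varepsilon(0,\cdot)\to w_0$ uniformly. By Theorem \ref{A.flow}, the inverse flows are equicontinuous on bounded sets. So every sequence $\varepsilon\to0$ has a subsequence along which $w^\varepsilon$ converges locally uniformly on $[0,\infty)\times\RR^2$. Its limit $\widetilde w$ is continuous, and $\widetilde w(0,\cdot)=w_0$.

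Let $\tau_\varepsilon\to\tau>0$. For $(s,y)$ in a bounded set and $\varepsilon$ small,
\[
\varepsilon^{-1}\omega^\varepsilon(\ell+\tau_\varepsilon/\varepsilon+s,y)=w^\varepsilon(\tau_\varepsilon+\varepsilon s,y)\bigl(e+O(\varepsilon)\bigr),
\]
which converges uniformly to $\widetilde w(\tau,y)e$. By Proposition \ref{P.BS}, it follows that $V^\varepsilon\to(0,K*\widetilde w)$ locally uniformly on $(0,\infty)\times\RR^2$.

Behind the wing we have $\divop(f^\varepsilon u^\varepsilon)=0$, that is,
\[
\partial_\tau\bigl(w^\varepsilon(1+\varepsilon V_1^\varepsilon)\bigr)+\divop_y\bigl(w^\varepsilon(V^\varepsilon)'\bigr)=0 .
\]
In the limit, $\widetilde w$ is a weak solution of \eqref{euler2}. Theorem \ref{A.Yud} gives $\widetilde w=w$, so the whole family converges.
\end{proof}

\section{Singular integrals on slabs}\label{S.singular}

We prove here the estimate used in Section \ref{S.forces}. It is important for Proposition \ref{P.drag} that the first constant in \eqref{QL2} is exactly one.

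\begin{lem}\label{L.singular}
Let $T$ be a matrix field with $\|T\|_{(4/3)}+\|T\|_{(2)}<\infty$. There is a solution $Q\in L^2_{\rm loc}(\RR^3)$ of $\Delta Q=\divop\divop T$ such that, for all $R\ge1$,
\begin{align}
\|Q\|_{L^2(\{|t|<R\})}&\le\|T\|_{L^2(\{|t|<2R\})}+C\|T\|_{(4/3)},\label{QL2}\\
\frac1{|B_R|}\int_{B_R}|Q|\,dx&\le CR^{-3/2}\|T\|_{(4/3)},\label{Qmean}
\end{align}
with an absolute constant $C$.
\end{lem}

\begin{proof}
Let $\mathcal R$ be the operator from matrix fields to functions with symbol $\xi_i\xi_j/|\xi|^2$. It has norm one on $L^2$, and it is bounded on $L^{4/3}$ by the Calder\'on--Zygmund theorem. Away from the origin its kernel $k$ is $O(|x|^{-3})$, so
\[
\|k(s,\cdot)\|_{L^{4/3}(\RR^2)}\le C|s|^{-3/2},\qquad\|k(s,\cdot)\|_{L^4(\RR^2)}\le C|s|^{-5/2}.
\]
Set $T_R:=T\,\mathbf 1_{\{|t|<2R\}}$, and let $R'>R$ and $|t|<R$. We apply the inequalities of Young and H\"older in $y$ and sum over the slabs outside $\{|t|<2R\}$. This gives
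\begin{align*}
\|\mathcal R(T_{R'}-T_R)(t,\cdot)\|_{L^2(\RR^2)}&\le CR^{-1/2}\|T\|_{(4/3)},\\
\|\mathcal R(T_{R'}-T_R)(t,\cdot)\|_{L^\infty(\RR^2)}&\le CR^{-3/2}\|T\|_{(4/3)} .
\end{align*}
Hence $\mathcal RT_{R'}$ converges in $L^2$ of each slab as $R'\to\infty$. Its limit $Q$ solves the equation, and $Q-\mathcal RT_R$ satisfies the same two bounds. The first of them and $\|\mathcal RT_R\|_{L^2}\le\|T_R\|_{L^2}$ give \eqref{QL2}. The second gives \eqref{Qmean}, because
\[
\frac1{|B_R|}\int_{B_R}|\mathcal RT_R|\,dx\le CR^{-9/4}\|T_R\|_{L^{4/3}}\le CR^{-3/2}\|T\|_{(4/3)} .\qedhere
\]
\end{proof}

\appendix

\section{Some classical results}\label{App}

Besides the basic Schauder and Calder\'on--Zygmund theories, we have used the following four theorems.

\begin{theo}[Log-Lipschitz flows, {\cite[Chapter 3]{BCD}}]\label{A.flow}
Let $Z(s,x)$ be a bounded continuous vector field on $\RR^n$ that is log-Lipschitz in $x$, uniformly in $s$. Then its trajectories are unique and global. The flow and its inverse are H\"older continuous in $(s,x)$ on bounded sets, with exponent and constant depending only on the set and on the bounds for $Z$.
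\end{theo}

Uniqueness and the Arzel\`a--Ascoli theorem then show that if such fields converge locally uniformly, with uniform bounds, so do their flows.

\begin{theo}[Schauder--Tychonoff]\label{A.ST}
Every continuous map from a nonempty compact convex subset of a Fr\'echet space into itself has a fixed point.
\end{theo}

\begin{theo}[Bogovski\u\i, {\cite[Section III.3]{Galdi}}]\label{A.Bog}
Let $B$ be a ball and $1<r<\infty$. Every function in $L^r(B)$ with integral zero is the divergence of a field in $W_0^{1,r}(B)$.
\end{theo}

\begin{theo}[Yudovich \cite{Yudovich}; see also \cite{MB}]\label{A.Yud}
For $w_0\in C_c^\infty(\RR^2)$, Equation \eqref{euler2} has a global smooth solution. It is the only weak solution in $L^\infty_{\rm loc}([0,\infty);L^1\cap L^\infty(\RR^2))$.
\end{theo}

\end{document}
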